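\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\eps{\varepsilon}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\disk{\mathbb D}
\def\Re{\operatorname{Re}}
\newcommand{\Pd}{{\mathcal P}_d}
\def\lineclear{\rule{0pt}{0pt}\nopagebreak\par\nopagebreak\noindent}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title[A near-linear number of Newton steps]{Finding All Roots of Every Complex Polynomial with a Near-Linear Number of Newton Steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $O(d\log(d/\eps))$ Newton steps suffice to find all roots of any complex polynomial of degree $d$, normalized to have its roots in the unit disk, with precision $\eps$ and with their multiplicities. The method is deterministic. It learns about the polynomial only through Newton steps at adaptively chosen points, needs only $2\log_2d+O(1)$ correct bits of each step, and spends a bounded number of further arithmetic operations per step. Newton's method from a fixed grid outside the disk needs at least order $d^2$ steps, and the known worst-case bounds for root finders based on low-precision evaluation are quadratic as well. Near-linear behavior had been observed in experiments on particular polynomials.

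If the roots are $\delta$-separated, then $O(d\log(d/\delta))$ steps produce one starting point for each root, and from these points Newton's method converges quadratically. For steps of fixed accuracy and $\eps\le d^{-2}$ we prove a matching lower bound, so that locating all roots has complexity $\Theta(d|\log\eps|)$. As an application, all centers of hyperbolic components of the Mandelbrot set of period dividing $n$ can be computed to $b$ bits in $2^n(n+b)^{O(1)}$ bit operations.
\end{abstract}

\maketitle

\section{Introduction}

How many Newton steps are needed to find all roots of a complex polynomial of degree $d$? Theory and experiment have given very different answers to this question.

Let $\Pd$ be the set of polynomials of degree $d\ge2$ with all roots in the unit disk $\disk$. Hubbard, Schleicher and Sutherland \cite{HSS} constructed $O(d\log^2d)$ starting points from which the Newton map $N_p(z)=z-p(z)/p'(z)$ finds all roots of every $p\in\Pd$. Schleicher \cite{Sch} proved that a similar grid contains $d$ points whose orbits reach precision $\eps$ after $O(d^4\log^2d+d^3\log^2d\,|\log\eps|)$ iterations in total. For randomly distributed roots, Bilarev, Aspenberg and Schleicher \cite{BAS} lowered this to $O(d^2\log^4d+d\log|\log\eps|)$. No result of this kind can go below $d^2$: an orbit that starts at a definite distance from $\disk$ needs order $d$ steps just to get there.

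The experiments reported in \cite[Section~8]{Sch} and by Randig, Schleicher and Stoll \cite{RSS} do much better. Their \emph{iterated refinement} method starts with few orbits and inserts new ones where neighboring orbits cease to move in parallel. For several families of polynomials, with degrees up to $10^9$, it finds all roots in between $O(d\log d)$ and $O(d\log^2d)$ iterations. The method is heuristic, and there is no guarantee that it finds all roots.

We prove that adaptive refinement can achieve this complexity for \emph{every} polynomial, with guaranteed success. Any refinement rule has to cope with the following difficulties:
\begin{itemize}
\item seen from outside, $m$ roots on a small circle differ from a single $m$-fold root by an amount that is exponentially small in $m$;
\item the effect of one root on the Newton step can be much smaller than the combined effect of the others;
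\item a few roots placed next to the test points can falsify the outcome of any small test;
\item a test with $d$ points is safe against this, but using it near each of the $d$ roots costs $d^2$ steps again.
\end{itemize}

To state the results, let $\alpha_1,\dots,\alpha_d$ be the roots of $p$, repeated according to multiplicity. A \emph{Newton step} at $z$ is an evaluation of the displacement $z-N_p(z)$, or equivalently of its reciprocal
\[
f(z):=\frac1{z-N_p(z)}=\frac{p'(z)}{p(z)}=\sum_j\frac1{z-\alpha_j}\;.
\]
The largest term in this sum has modulus $1/\rho(z)$, where $\rho(z):=\min_j|z-\alpha_j|$. We say that the step has \emph{accuracy} $\beta\in(0,1]$ if the reported value differs from $f(z)$ by at most $\beta/\rho(z)$; at a root, anything may be reported. Since $|f|\le d/\rho$, it is enough to know the displacement with relative error $\beta/(2d)$. A finite set \emph{locates the roots with precision $\eps$} if its Hausdorff distance from the set of roots is at most $\eps$. We always assume $0<\eps\le1/4$, and we put $\beta_0:=2^{-22}$.

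\begin{theorem}[Near-linear complexity]\label{Thm:Main}\lineclear
There is a deterministic algorithm that is given $d$ and $\eps$, has access to $p\in\Pd$ only through Newton steps at points of its choice, and achieves the following for every $p\in\Pd$.
\begin{itemize}
\item \textbf{Location:} with $O(d\log(d/\eps))$ steps of accuracy $\beta_0$, it locates the roots with precision $\eps$.
\item \textbf{Multiplicities:} with $O(d\log(d/\eps))$ steps of accuracy $\beta_0/d$, it finds points $z_1,\dots,z_d$ such that $|z_j-\alpha_j|\le\eps$ for all $j$, after renumbering the roots.
\item \textbf{Starting points:} suppose the roots are simple and have mutual distance at least $\delta\in(0,1]$, where $\delta$ need not be known. With $O(d\log(d/\delta))$ steps of accuracy $\beta_0/d$, it finds points $z_1,\dots,z_d$ such that $|N_p^{\circ k}(z_j)-\alpha_j|\le4^{-2^k}$ for all $j$ and all $k\ge0$. Iterating $N_p$ from these points thus gives precision $\eps$ after a total of
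\[
O\bigl(d\log(d/\delta)+d\log|\log\eps|\bigr)
\]
Newton steps.
\end{itemize}
All implied constants are absolute. In each case, the number of additional arithmetic operations and comparisons obeys the same bound as the number of Newton steps.
\end{theorem}

These bounds count every step that is performed, not only those on successful orbits. In the first two statements, $\log_2d+23$ and $2\log_2d+23$ correct bits of each displacement suffice, however small $\eps$ is. If the roots are independent and uniformly distributed in $\disk$, then two of them are closer than $s$ with probability at most $d^2s^2$. The expected total number of steps is then $O(d\log d+d\log|\log\eps|)$.

Our second theorem shows that the number of steps is optimal for fixed accuracy, and that a number of bits proportional to $\log d$ is necessary.

\begin{theorem}[Lower bounds]\label{Thm:Lower}\lineclear
Suppose a deterministic algorithm locates the roots of every $p\in\Pd$ with precision $\eps$, using at most $k$ Newton steps and no other information on $p$.
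\begin{enumerate}
\item Even if the steps are exact, $k\ge d/2$.
\item If the steps are only known to have accuracy $\beta$, and $\eps\le d^{-2}$, then
\[
k\ge\frac{d\,|\log\eps|}{7\log(100/\beta)}\;.
\]
\item If the displacements are only known with relative error $\sigma\in(0,1]$, then $k\ge\frac34(\sigma d)^2$.
\end{enumerate}
\end{theorem}

Thus for fixed $\beta\le\beta_0$ and all $\eps\le d^{-2}$, the complexity of locating the roots is $\Theta(d|\log\eps|)$. In particular, it is $\Theta(d\log d)$ for $\eps=d^{-2}$.

Because so little precision is needed, Theorem~\ref{Thm:Main} also gives near-linear \emph{bit} complexity whenever the Newton map can be evaluated quickly and stably. We carry this out for one of the families studied in \cite{RSS} and by Mihalache and Vigneron \cite{MV}, who observe linear running time in practice.

\begin{theorem}[Centers of hyperbolic components]\label{Thm:Centers}\lineclear
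The $2^{n-1}$ centers of hyperbolic components of the Mandelbrot set with period dividing $n$ can be computed with precision $2^{-b}$, deterministically, in $2^n(n+b)^{O(1)}$ bit operations.
\end{theorem}

\noindent\emph{Related Root Finders.}
If the coefficients are given, Pan's algorithm \cite{P1} finds all roots in a near-linear number of arithmetic operations. In exact arithmetic it could be combined with interpolation from $O(d)$ Newton steps. This route needs order $d$ bits per number, and hence order $d^2$ bit operations. For instance, the Newton maps of $z^d$ and $z^d-2^{-d}$ differ by less than $2^{-d}$ outside $\disk$. The point of Theorem~\ref{Thm:Main} is that the near-linear count holds at logarithmic precision.

The closest earlier work concerns polynomials given by an evaluation oracle, a model studied by Louis and Vempala \cite{LV} for the largest root of a real-rooted polynomial. Pan \cite[Main Theorems 1 and 4]{P2}, \cite[Theorem~1.7]{P3} finds all roots with $d^2$ evaluations, up to logarithmic factors and with a milder dependence on $\eps$ than ours. He obtains a near-linear number if the roots are random. Faster variants perform well in tests \cite{IP}, but we know of no subquadratic worst-case bound for them. For the simultaneous iterations of Weierstrass and of Ehrlich and Aberth, even general convergence fails \cite{ReSS,GSS}.

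Several of our tools are classical. The subdivision into squares goes back to Weyl \cite{W}. Counting roots by discretized Cauchy integrals goes back to Delves and Lyness \cite{DL} and Sch\"onhage \cite{Scho}, and the two are combined in \cite{P2,IP}. Taking a median to suppress outliers is a standard device. What is new here is a deterministic count whose cost and error are both proportional to the \emph{local} number of roots, together with a system of weights in which these errors do not accumulate.

\medskip
\noindent\emph{Scope of the Results.}
While the roots are being located, each point receives a single Newton step. Longer orbits occur only in the last statement of Theorem~\ref{Thm:Main}. Our algorithm is therefore not the one of \cite{RSS}, whose analysis remains open. All parameters are explicit, but they were chosen to keep the proofs short, and the resulting constant is of the order $10^{10}$. We have not implemented the algorithm and make no claim about its practical speed.

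\medskip
\noindent\emph{Notation.}
We fix $p\in\Pd$. We write $D_R(c)$ for the open disk of radius $R$ around $c$, and $\nu_c(R)$ for the number of roots in it. Roots are always counted with multiplicity, and $\log$ is the natural logarithm. When we count arithmetic operations, numbers that depend only on $d$ (the shapes of our grids, and quadrature rules) are regarded as precomputed. Their computation is included in the bit counts of Section~\ref{Sec:Centers}.

\medskip
\noindent\emph{Outline of the proof and of the paper.}
An average of a bounded number of Newton steps on a circle, which we call a probe, counts the roots inside the circle, up to an error caused mainly by roots close to it (Section~\ref{Sec:Probes}). Suppose we know that there are at most $W$ roots near a square. We surround the square by a two-dimensional grid of at least $4W$ probes. Each nearby root can ruin one probe, and its average influence on the others is small. So the median of the probes counts the roots near the square with error at most $W/32$ (Section~\ref{Sec:GoodProbes}).

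This count gives an upper bound for each of the four subsquares. The error is so small that even four copies of it add up to a fraction of $W$. Hence the sum of the bounds over all squares stays $O(d)$, and each halving of the squares costs $O(d)$ Newton steps (Section~\ref{Sec:Refinement}). We determine the multiplicities in Section~\ref{Sec:Multiplicities} and the starting points in Section~\ref{Sec:Separated}. Section~\ref{Sec:Lower} contains the lower bounds, and Section~\ref{Sec:Centers} the application to the Mandelbrot set.

\section{Counting Roots by Newton Steps}\label{Sec:Probes}

If $p(z)=(z-c)^m$, then $(z-c)/(z-N_p(z))=m$ for all $z\ne c$. In this section we estimate how well an average of this quotient counts the roots of an arbitrary polynomial. We fix once and for all
\[
t:=2^9,\qquad q:=32\,t=2^{14},\qquad\omega:=e^{2\pi i/q}\;.
\]

Given a center $c\in\C$, the \emph{probe} with offset $x\ne0$ consists of the $q$ points $z_k=c+x\omega^k$, for $0\le k<q$. Its \emph{value} is
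\[
S(x):=\frac1q\sum_k\frac{z_k-c}{z_k-N_p(z_k)}=\frac1q\sum_kx\omega^kf(z_k)\;.
\]
We write $\tilde S(x)$ for the same sum formed with the reported values of $f$.

For a root $\alpha$, put $w:=(\alpha-c)/x$. Let $v:=w^q$ if $|w|<1$, and $v:=w^{-q}$ otherwise. The \emph{influence} of $\alpha$ on the probe, and the total influence, are
\[
e_\alpha(x):=\frac{|v|}{|1-v|}\in[0,\infty]\;,\qquad e(x):=\sum_je_{\alpha_j}(x)\;.
\]

\begin{lemma}[A probe counts roots]\label{Lem:Probe}\lineclear
Suppose $e(x)<\infty$. Then
\begin{enumerate}
\item $|S(x)-\nu_c(|x|)|\le e(x)$;
\item $|x|/\rho(z_k)\le q\,(1+e(x))$ for all $k$;
\item $|\tilde S(x)-S(x)|\le\beta q\,(1+e(x))$ if the $q$ Newton steps have accuracy $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A root $\alpha$ contributes
\[
\frac1q\sum_k\frac{\omega^k}{\omega^k-w}=\frac1{1-w^q}
\]
to $S(x)$. This equals $1+v/(1-v)$ if $|w|<1$, and $-v/(1-v)$ otherwise. Summing over the roots gives (1).

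Next, $|1-w^q|=|(\omega^k)^q-w^q|\le q\max(1,|w|)^q\,|\omega^k-w|$. Therefore
\[
\frac{|x|}{|z_k-\alpha|}=\frac1{|\omega^k-w|}\le\frac q{|1-v|}\le q\,(1+e_\alpha(x))\;.
\]
This proves (2). Claim (3) follows from (2) and the definition of accuracy.
\end{proof}

\section{Good Probes}\label{Sec:GoodProbes}

A single probe can be arbitrarily wrong. We now construct a grid of probes around a square so that most of them are nearly right, wherever the roots lie.

Distant roots have a small but positive influence, and there may be many of them. We account for this by letting every root contribute to every square.

\begin{definition}[Load of a square]\lineclear
For a square $Q$ with center $c$ and side length $r$, let
\[
\kappa_Q(\alpha):=\min\left\{1,\left(\frac{4r}{|\alpha-c|}\right)^{12}\right\}\;.
\]
The \emph{load} of $Q$ is $\mu(Q):=\sum_j\kappa_Q(\alpha_j)$.
\end{definition}

The load is at most $d$, and it is at least $1$ if $Q$ contains a root.

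\begin{definition}[Grid of probes]\label{Def:Grid}\lineclear
Let $Q$ be a square with center $c$ and side length $r$, and let $W\ge1$. Let $M$ be the least positive integer with $tM^2\ge4W$, and put $h:=2\pi/M$. The \emph{grid} of $(Q,W)$ consists of the $tM^2$ probes with center $c$ and offsets
\[
x_{a,b}:=3r\exp\bigl((a+ib)h/q\bigr),\qquad0\le a<tM,\quad0\le b<M\;.
\]
We denote by $E(Q,W)$ a median of the $tM^2$ numbers $\Re\tilde S(x_{a,b})$.
\end{definition}

The points of the grid lie on $tM$ concentric circles, with $qM$ equidistant points on each. The radii satisfy $3r\le|x_{a,b}|<3re^{\pi/16}<3.7\,r$. Since $M^2\le2(M-1)^2+2$, the number of points is at most
\begin{equation}\label{Eq:Cost}
q\,(8W+2t)\le q\,(8+2t)\,W\;.
\end{equation}

\begin{lemma}[Influence of one root]\label{Lem:Influence}\lineclear
(1) If $|\alpha-c|\le4r$, then we can omit at most one probe of the grid so that the influences of $\alpha$ on the remaining probes add up to at most $3M^2$.

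\noindent(2) If $|\alpha-c|>4r$, then the influences of $\alpha$ on all probes of the grid add up to at most $M^2\kappa_Q(\alpha)$.
\end{lemma}

\begin{proof}
(1) If $\alpha=c$, all influences vanish. Otherwise write $\alpha-c=3r\exp(\zeta/q)$. For the probe $x_{a,b}$ we have $w^q=\exp(\zeta-(a+ib)h)=e^{s+i\theta}$ with real $s$ and $|\theta|\le\pi$, and
\[
e_\alpha(x_{a,b})=\frac1{\bigl|e^{|s|+i\theta}-1\bigr|}\;.
\]
From $|e^{|s|+i\theta}-1|^2=(e^{|s|}-1)^2+4e^{|s|}\sin^2(\theta/2)$ we obtain the two bounds
\begin{equation}\label{Eq:TwoBounds}
e_\alpha(x_{a,b})\le\frac{\pi/2}{\max(|s|,|\theta|)}\;,\qquad e_\alpha(x_{a,b})\le\frac1{e^{|s|}-1}\;.
\end{equation}

Choose $a_0,b_0\in\Z$ so that the real and imaginary parts of $\zeta-(a_0+ib_0)h$ are at most $h/2$ in absolute value. Omit the probe with indices $(a_0,b_0\bmod M)$, if there is one. For each remaining probe, choose the representative of $b$ modulo $M$ so that $|b-b_0|\le M/2$. Then
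\[
|s|\ge\left(|a-a_0|-\tfrac12\right)h\;,\qquad|\theta|\ge\left(|b-b_0|-\tfrac12\right)h\;.
\]

First consider the probes with $|a-a_0|\le M/2$. For these, $k:=\max(|a-a_0|,|b-b_0|)$ satisfies $1\le k\le M/2$, and each value of $k$ occurs at most $8k$ times. We have $\max(|s|,|\theta|)\ge kh/2$, so the first bound in \eqref{Eq:TwoBounds} gives influence at most $M/(2k)$. These probes contribute at most $\sum_{k\le M/2}8k\cdot M/(2k)\le2M^2$.

For the other probes $|a-a_0|\ge(M+1)/2$, and each value of $|a-a_0|$ occurs at most $2M$ times. The successive values give $|s|\ge\pi+jh$ for $j=0,1,2,\dots$. By the second bound in \eqref{Eq:TwoBounds}, these probes contribute at most
\[
2M\sum_{j\ge0}\frac1{e^{\pi+jh}-1}\le\frac{2M}{22}\sum_{j\ge0}e^{-jh}\le\frac M{11}\left(1+\frac M{2\pi}\right)\le M^2\;.
\]

(2) For every probe of the grid,
\[
|v|=\left(\frac{|x|}{|\alpha-c|}\right)^q\le\left(\frac{3.7}4\right)^q\kappa_Q(\alpha)\le\frac{\kappa_Q(\alpha)}{2t}\;.
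\]
Hence each of the $tM^2$ influences is at most $2|v|\le\kappa_Q(\alpha)/t$.
\end{proof}

\begin{proposition}[The median counts roots]\label{Prop:Median}\lineclear
Suppose that $W\ge\max(1,\mu(Q))$ and that the Newton steps have accuracy $\beta_0$. Then
\[
\nu_c(3r)-\frac W{32}\;\le\;E(Q,W)\;\le\;\nu_c(4r)+\frac W{32}\;.
\]
This remains true if arbitrary values are reported at the points $z$ with $\rho(z)<r/(qW)$, and if each $\Re\tilde S(x)$ is computed with a rounding error of at most $1/500$.
\end{proposition}

\begin{proof}
Call a probe \emph{good} if $e(x)<W/40$. We claim that more than half of the probes are good.

At most $\mu(Q)\le W\le tM^2/4$ roots satisfy $|\alpha-c|\le4r$. For each of them, omit a probe as in Lemma~\ref{Lem:Influence}. This removes at most a quarter of all probes. By the same lemma, the sum of $e(x)$ over the remaining probes is at most $3M^2\mu(Q)\le3M^2W$. So at most $120M^2<tM^2/4$ of these fail to be good, and the claim follows.

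By Lemma~\ref{Lem:Probe}~(2), the points of a good probe satisfy
\[
\rho(z)\ge\frac{3r}{q(1+W/40)}\ge\frac r{qW}\;,
\]
so the values reported there have accuracy $\beta_0$. We have $\beta_0q=1/256$ and $W\ge1$. By Lemma~\ref{Lem:Probe}~(1) and (3), the computed value of $\Re\tilde S(x)$ for a good probe differs from $\nu_c(|x|)$ by at most
\[
\frac W{40}+\frac{1+W/40}{256}+\frac1{500}<\frac W{32}\;.
\]
Finally, $\nu_c(3r)\le\nu_c(|x|)\le\nu_c(4r)$. So more than half of the numbers lie in the asserted interval, and then so does every median.
\end{proof}

\section{Iterated Refinement}\label{Sec:Refinement}

Proposition~\ref{Prop:Median} needs an upper bound for the load of a square. In this section we show that it also supplies such bounds for the four subsquares, and that the sum of all bounds stays linear in $d$.

\begin{lemma}[Load of a subsquare]\label{Lem:Subsquare}\lineclear
Let $Q$ have center $c$ and side length $r$, and let $Q'$ be one of its four quarters. Then $\mu(Q')\le\nu_c(3r)+\mu(Q)/16$.
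\end{lemma}

\begin{proof}
Each root in $D_{3r}(c)$ contributes at most $1$ to $\mu(Q')$. Suppose now that $|\alpha-c|\ge3r$. The center $c'$ of $Q'$ satisfies $|c-c'|<0.36\,r$, so $|\alpha-c'|\ge0.88\,|\alpha-c|$. Therefore
\[
\kappa_{Q'}(\alpha)\le\left(\frac{2r}{0.88\,|\alpha-c|}\right)^{12}=\left(\frac2{2.64}\right)^{12}\left(\frac{3r}{|\alpha-c|}\right)^{12}\le\frac{\kappa_Q(\alpha)}{16}\;.\qedhere
\]
\end{proof}

\begin{definition}[Refinement process]\label{Def:Process}\lineclear
Generation $0$ consists of the closed square $Q_0=[-1,1]^2$ with weight $W(Q_0):=d$. To obtain the next generation, treat each square $Q$ of the current one as follows. Perform a Newton step at every point of the grid of $(Q,W(Q))$, and compute
\[
W':=E(Q,W(Q))+W(Q)/8\;.
\]
If $W'\ge1$, then the four closed quarters of $Q$ enter the next generation, each with weight $W'$. If $W'<1$, they are discarded.
\end{definition}

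The squares of generation $\ell$ have side length $2^{1-\ell}$. They are treated independently of each other, and all Newton steps of one generation can be performed in parallel.

\begin{theorem}[Bounded total weight]\label{Thm:Weight}\lineclear
If the Newton steps have accuracy $\beta_0$, then in every generation
\begin{enumerate}
\item each square satisfies $W(Q)\ge\max(1,\mu(Q))$;
\item the squares cover all roots;
\item the sum of all weights is at most $700\,d$.
\end{enumerate}
In particular, each generation has at most $700\,d$ squares and is processed with $O(d)$ Newton steps and $O(d)$ further operations.
\end{theorem}

\begin{proof}
All three claims hold in generation $0$. Suppose they hold in a generation with side length $r$, and let $Q$ be one of its squares, with center $c$ and weight $W$. By Lemma~\ref{Lem:Subsquare} and Proposition~\ref{Prop:Median}, every quarter $Q'$ of $Q$ satisfies
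\[
\mu(Q')\le\nu_c(3r)+\frac W{16}\le E(Q,W)+\frac{3W}{32}\le W'\;.
\]
This proves (1). If $Q'$ contains a root, then $W'\ge\mu(Q')\ge1$, so $Q'$ is not discarded. This proves (2).

The upper bound in Proposition~\ref{Prop:Median} gives
\begin{equation}\label{Eq:NewWeight}
W'\le\nu_c(4r)+\frac5{32}\,W\;.
\end{equation}
The centers of the current squares lie on a square lattice of mesh $r$, so each root belongs to at most $64$ of the disks $D_{4r}(c)$. The total weight of the next generation is thus at most
\[
4\cdot64\,d+\frac58\cdot700\,d<700\,d\;,
\]
which proves (3). The bound on the number of steps follows from (3) and \eqref{Eq:Cost}. The same bound holds for the other operations, because a median can be found with a linear number of comparisons \cite{BFPRT}.
\end{proof}

A square may survive without containing a root. However, it cannot be far from one.

\begin{lemma}[No spurious squares]\label{Lem:Spurious}\lineclear
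If a square of the refinement process has side length $r$, then its center has distance at most $300\sqrt d\,r$ from some root.
\end{lemma}

\begin{proof}
Call a square with center $c'$ and side length $r'$ \emph{empty} if $\nu_{c'}(4r')=0$. By \eqref{Eq:NewWeight}, the quarters of an empty square get less than a quarter of its weight. Let $k$ be the least integer with $4^k>700\,d$, so that $2^k\le53\sqrt d$. All weights lie in $[1,700\,d]$, so a square of the process cannot have $k$ consecutive empty ancestors. Moreover, $Q_0$ is not empty. Hence the given square is contained in a non-empty square of side length at most $2^kr$, and its center is within $5\cdot2^kr$ of a root.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}, location]
Run the refinement process until $r\le\eps/(300\sqrt d)$, and output the centers of the last generation. They locate the roots with precision $\eps$ by Theorem~\ref{Thm:Weight}~(2) and Lemma~\ref{Lem:Spurious}. There are $O(\log(d/\eps))$ generations, and each costs $O(d)$.
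\end{proof}

\section{Multiplicities}\label{Sec:Multiplicities}

The weights count roots only approximately. Once the roots are covered by $O(d)$ small squares, we know contours that avoid them, and exact counts follow from the argument principle.

\begin{proposition}[Exact counts]\label{Prop:Count}\lineclear
Suppose the roots are covered by at most $700\,d$ given closed squares from a square tiling of mesh $r$. Then $O(d\log d)$ Newton steps of accuracy $\beta_0/d$, and $O(d\log d)$ further operations, yield points $z_1,\dots,z_d$ with $|z_j-\alpha_j|\le25000\,d\,r$ for all $j$, after renumbering the roots. All these steps are performed at points $z$ with $\rho(z)\ge2r$.
\end{proposition}

\begin{proof}
Surround each given square by the block of $5\times5$ tiles centered at it. Let $\mathcal A$ be the set of all tiles in these blocks; it has at most $17500\,d$ elements. Divide $\mathcal A$ into classes that are connected via common edges. This can be done in $O(d\log d)$ operations by sorting. The union of the tiles in a class has diameter less than $25000\,d\,r$.

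Call an edge \emph{exposed} if it belongs to exactly one tile of $\mathcal A$. There are at most $70000\,d$ exposed edges. Every root lies in the central tile of a block, so it is interior to the union of exactly one class, and it has distance at least $2r$ from all exposed edges. The number of roots in a class is therefore $\frac1{2\pi i}\int f(z)\,dz$, taken over its positively oriented exposed edges.

We evaluate the integral over each edge by the Gauss--Legendre rule with $m:=\lceil\log_2(d^2/\beta_0)\rceil$ nodes. This rule integrates the interpolation polynomial at the nodes, and its weights are positive. Let $\Pi$ be the monic polynomial of degree $m$ that vanishes at the nodes. At a point $z$ of the edge, the interpolation error for $1/(z-\alpha)$ has modulus
\[
\left|\frac{\Pi(z)}{\Pi(\alpha)\,(z-\alpha)}\right|\le\frac{r^m}{(2r)^{m+1}}=\frac{2^{-m}}{2r}\;.
\]
So the quadrature error on one edge is at most $d\,2^{-m}/2\le\beta_0/(2d)$. Since the weights are positive, the errors in the reported values of $f$ add at most $r\cdot(\beta_0/d)/(2r)=\beta_0/(2d)$. The total error over all edges is at most $70000\,\beta_0<1/50$.

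Rounding to the nearest integer thus gives the exact number of roots in each class. For each class, we output one of its points as many times as it contains roots.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}, multiplicities]
Run the refinement process until $r\le\eps/(25000\,d)$ and apply Proposition~\ref{Prop:Count} to the last generation. The total cost is $O(d\log(d/\eps))$.
\end{proof}

\section{Separated Roots}\label{Sec:Separated}

If the roots are simple, we can stop refining as soon as the approximations are far apart compared to their errors. From then on, the ordinary Newton iteration takes over. The criterion we need is of a well-known type; compare \cite[Section~6]{Sch}.

\begin{lemma}[Quadratic convergence]\label{Lem:Quadratic}\lineclear
Suppose that $|z_j-\alpha_j|\le\eta$ for all $j$, and $|z_i-z_j|\ge8d\eta$ for all $i\ne j$. Then $|N_p^{\circ k}(z_j)-\alpha_j|\le4\eta\cdot4^{-2^k}$ for all $j$ and all $k\ge0$.
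\end{lemma}

\begin{proof}
Let $|z-\alpha_j|\le\eta$. Then $|z-\alpha_i|\ge(8d-3)\eta\ge5d\eta$ for $i\ne j$, so $g:=\sum_{i\ne j}1/(z-\alpha_i)$ satisfies $|g|\le1/(5\eta)$. Hence
\[
|N_p(z)-\alpha_j|=\left|\frac{(z-\alpha_j)^2g}{1+(z-\alpha_j)g}\right|\le\frac{|z-\alpha_j|^2}{4\eta}\;.
\]
The claim follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}, starting points]
Apply the second statement of the theorem with the precisions $\eta=(2d)^{-1},(2d)^{-2},(2d)^{-4},\dots$, and stop as soon as the output satisfies $|z_i-z_j|\ge8d\eta$ for all $i\ne j$. This condition can be tested in $O(d\log d)$ operations \cite{SH}, and it holds once $\eta\le\delta/(10d)$. So the last precision satisfies $\eta\ge(\delta/10d)^2$. The run with precision $\eta$ costs $O(d|\log\eta|)$, and these bounds double from one run to the next. The total is therefore $O(d\log(d/\delta))$.

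Since $\eta\le1/4$, Lemma~\ref{Lem:Quadratic} gives $|N_p^{\circ k}(z_j)-\alpha_j|\le4^{-2^k}$. This is at most $\eps$ once $k\ge\log_2|\log\eps|$.
\end{proof}

\begin{remark}
The polynomials $g^{\circ n}(z)-z$ with $g$ quadratic, which are used in the experiments of \cite{Sch,RSS}, allow a Newton step in $O(\log d)$ arithmetic operations. For $\eps=d^{-O(1)}$, Theorem~\ref{Thm:Main} then gives all roots in $O(d\log^2d)$ arithmetic operations. This is the order of the smallest running times reported in \cite{RSS}.
\end{remark}

\section{Lower Bounds}\label{Sec:Lower}

We now prove Theorem~\ref{Thm:Lower}. All three parts rest on the same observation. If one sequence of answers is admissible for two polynomials, then the algorithm gives the same output for both. Their sets of roots must then have Hausdorff distance at most $2\eps\le1/2$.

\begin{proof}[Proof of Theorem~\ref{Thm:Lower}]
(1) Run the algorithm on $z^d$, and suppose it uses the points $z_1,\dots,z_l$ with $l<d/2$. For $\tau\ge0$, the polynomials
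\[
p_\tau(z):=z^d+\tau\prod_i(z-z_i)^2
\]
have the same value and derivative as $z^d$ at each $z_i$, and so the same Newton step. The largest modulus of a root of $p_\tau$ depends continuously on $\tau$, vanishes for $\tau=0$, and is unbounded. For some $\tau$ it equals $3/4$, which is a contradiction.

(2) Let $a_j:=-1/2+(j-1)/d$ for $j=1,\dots,d$, and $R:=\beta/(100\,d)$. We maintain closed disks $B_j$ with centers $b_j$ and radii $R_j$, starting with $b_j=a_j$ and $R_j=R$. The disks only shrink, and all answers will be admissible for every polynomial that has one root $\alpha_j$ in each $B_j$.

When the algorithm asks for a step at $z$, choose $j$ so that $|z-a_j|$ is minimal. Move $b_j$ by $R_j/2$, directly away from $z$, and then multiply $R_j$ by $\beta/100$. The new disk lies in the old one, and now $R_j\le(\beta/50)|z-b_j|$. We report $\sum_i1/(z-b_i)$.

To check the accuracy, let $\alpha_i\in B_i$ for all $i$. The error in the $j$-th term is at most
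\[
\frac{R_j}{|z-b_j|\,|z-\alpha_j|}\le\frac\beta{50\,\rho(z)}\;.
\]
Put $u:=\min_{i\ne j}|z-a_i|\ge1/(2d)$. For $i\ne j$, both $|z-b_i|$ and $|z-\alpha_i|$ are within a factor $2$ of $|z-a_i|$; in particular $\rho(z)\le2u$. For $T\ge u$, at most $2dT+1\le4dT$ of the $a_i$ are within distance $T$ of $z$. So the errors in the other terms add up to at most
\[
4R\sum_{i\ne j}\frac1{|z-a_i|^2}\le4R\int_u^\infty4dT\cdot\frac2{T^3}\,dT=\frac{32Rd}u\le\frac{0.64\,\beta}{\rho(z)}\;.
\]
Hence the answer has accuracy $\beta$.

After at most $k$ steps, some disk $B_j$ has been shrunk at most $k/d$ times. Its root may be $b_j$ or $b_j+R_j$, with all other roots unchanged. Therefore $(\beta/100)^{1+k/d}/d\le R_j\le2\eps$. As $\eps\le d^{-2}$, this gives
\[
(k+d)\log(100/\beta)+d\log2\ge\frac d2\,|\log\eps|\;.
\]
By (1) we have $d\le2k$, so the left hand side is at most $\frac72k\log(100/\beta)$.

(3) At each point $z$, report the displacement $z/d$, which is exact for $z^d$. If $s$ is the displacement of $z^{d-1}(z-\alpha)$ at $z$, and $|z-\alpha|\ge1/(\sigma d)$ with $\alpha\in\disk$, then
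\[
\left|\frac zd-s\right|=\frac{|\alpha|}{d\,|z-\alpha|}\,|s|\le\sigma|s|\;.
\]
So the disks of radius $1/(\sigma d)$ around the chosen points must cover the annulus $1/2<|\alpha|<1$. Comparing areas gives $k\ge\frac34(\sigma d)^2$.
\end{proof}

\section{Bit Complexity and the Mandelbrot Set}\label{Sec:Centers}

We first record that the algorithm works with short numbers throughout. We then verify the resulting hypothesis for the centers of hyperbolic components.

\begin{proposition}[Bit complexity]\label{Prop:Bits}\lineclear
Suppose there is a routine that, given $B\ge\log_2d$ and a point $z$ with $|z|\le8$ and $O(B)$-bit dyadic coordinates, returns an $O(B)$-bit number in time $\mathsf T(B)$. Suppose this number is within $2^{-B}$ of $f(z)$ whenever $\rho(z)\ge2^{-B}$. Then all roots can be found with precision $\eps$, and with their multiplicities, in $d\,B^{O(1)}\,\mathsf T(B)$ bit operations, for some $B=O(\log(d/\eps))$.
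\end{proposition}

\begin{proof}
We run the algorithm of Section~\ref{Sec:Multiplicities}. All its Newton steps are performed in $D_{7.5}(0)$, where $\rho\le9$. All side lengths satisfy $r\ge\eps/(50000\,d)$, and all weights are at most $700\,d$. By Propositions~\ref{Prop:Median} and \ref{Prop:Count}, the reported values matter only at points with
\[
\rho(z)\ge\rho_0:=\frac{\eps}{50000\,d\cdot700\,qd}\;.
\]
Replace each point $z$ by a dyadic point within $2^{-B}$ and call the routine there. If $\rho(z)\ge\rho_0\ge2^{1-B}$, the result differs from $f(z)$ by at most $2^{-B}(1+2d/\rho_0^2)$. For a suitable $B=O(\log(d/\eps))$ this is less than $\beta_0/(9d)$, so the step has accuracy $\beta_0/d$.

Both propositions tolerate a fixed absolute rounding error in the sums, so fixed-point arithmetic with $O(B)$ bits suffices. The weights can be stored exactly, as they grow by only three bits per generation. Each grid point, and each node and weight of the quadrature rule, can be computed to $O(B)$ bits in $B^{O(1)}$ bit operations.
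\end{proof}

Let $g_c(z):=z^2+c$ and $P_n(c):=g_c^{\circ n}(0)$, so that $P_1=c$ and $P_{k+1}=P_k^2+c$. The polynomial $P_n$ has degree $2^{n-1}$, and its roots are the centers of the hyperbolic components of period dividing $n$. Recall the elementary fact that $|P_n(c)|\le2$ implies $|P_k(c)|\le2$ for all $k\le n$. In particular, the roots and the Mandelbrot set lie in $\{|c|\le2\}$. We will use the theorem of Douady and Hubbard \cite{DH} that the multiplier of the attracting cycle maps each hyperbolic component conformally onto $\disk$.

A general polynomial of degree $d$ can be exponentially small in $d$ at a definite distance from its roots. The next lemma shows that this does not happen for $P_n$.

\begin{lemma}[Size of $P_n$ and distance to its roots]\label{Lem:Size}\lineclear
Let $\Delta$ be the distance from $c\in\C$ to the nearest root of $P_n$. Then
\begin{enumerate}
\item $|P_n(c)|\ge5^{-n}\min(1,\Delta)/10$;
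\item if $|P_n(c)|\ge1$, then $|P_n'(c)/P_n(c)|\le10^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\tau:=|P_n(c)|$ satisfies $0<\tau<5^{-n}/10$. Then $|P_k(c)|\le2$ for $k\le n$. For $|z|\le2\tau$, induction on $k$ gives
\[
|g_c^{\circ k}(z)-P_k(c)|\le5^{k-1}\cdot4\tau^2<\tau\qquad(1\le k\le n)\;.
\]
So $g_c^{\circ n}$ maps the disk $\{|z|\le2\tau\}$ into its interior and has a fixed point there. Let $m\mid n$ be the exact period of this point. Its multiplier $\lambda$ satisfies $|\lambda|\le4\tau\cdot5^{m-1}\le5^n\tau<1$. Hence $c$ lies in a hyperbolic component of period $m$.

Let $\gamma\colon\disk\to\{|c|\le2\}$ be the inverse of the multiplier map of this component. Then $c=\gamma(\lambda)$, and $\gamma(0)$ is a root of $P_n$. By the Schwarz lemma, $\Delta\le|\gamma(\lambda)-\gamma(0)|\le4|\lambda|\le4\cdot5^n\tau$.

(2) Suppose $c_0$ is a root of $P_n$ with $|c-c_0|\le5^{-n}$. Induction on $k\le n$ gives
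\[
|P_k(c)-P_k(c_0)|\le\frac{5^k-1}4\,|c-c_0|<\frac14\;,
\]
so $|P_n(c)|<1/4$. Therefore $|P_n(c)|\ge1$ implies $\Delta>5^{-n}$, and then $|P_n'(c)/P_n(c)|\le2^{n-1}/\Delta\le10^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Centers}]
Let $n\ge2$. We apply Proposition~\ref{Prop:Bits} to $p(z)=P_n(3z)$, with $d=2^{n-1}$ and $\eps=2^{-b-2}$. Put $u_j:=P_j'(c)/P_j(c)$. It suffices to compute $u_n$ with error at most $2^{-B-2}$ in time $(n+B)^{O(1)}$, for $|c|\le24$ and $\Delta\ge2^{-B}$.

Let $L:=2^{B+5n+10}$. We compute $P_k(c)$ and $P_k'(c)$ in fixed-point arithmetic from the recursions $P_{k+1}=P_k^2+c$ and $P'_{k+1}=2P_kP_k'+1$. We stop at the first $k$ for which the computed value of $|P_k(c)|$ exceeds $2L$, or at $k=n$. Up to this point all numbers are bounded by $L^{O(n)}$, and rounding errors are amplified by at most $L^{O(n)}$.

We have $|P_k(c)|\ge1/L$: this is clear if $k<n$, and it follows from Lemma~\ref{Lem:Size}~(1) if $k=n$. So $O(n\log L)$ bits suffice to obtain $2^{n-k}u_k$ with error at most $2^{-B-3}$. We return this number. (If the computed denominator is less than $1/(2L)$ in modulus, or the result exceeds $L$ in modulus, we return $0$; neither happens when $\Delta\ge2^{-B}$.)

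It remains to compare $2^{n-k}u_k$ with $u_n$ when $k<n$. In this case $|P_j(c)|\ge L$ for all $j\ge k$, and $|u_j|\le10^n$ for $k\le j\le n$ by Lemma~\ref{Lem:Size}~(2). The recursions give
\[
u_{j+1}-2u_j=\frac{1-2c\,u_j}{P_{j+1}(c)}\;.
\]
Consequently
\[
|u_n-2^{n-k}u_k|\le2^n\cdot\frac{1+48\cdot10^n}L\le2^{-B-3}\;.
\]
This provides the required routine, and the theorem follows.
\end{proof}

\begin{thebibliography}{BFPRT}

\bibitem[BAS]{BAS} Todor Bilarev, Magnus Aspenberg, and Dierk Schleicher, \emph{On the speed of convergence of Newton's method for complex polynomials}. Math. Comp. \textbf{85} (2016), 693--705.

\bibitem[BFPRT]{BFPRT} Manuel Blum, Robert Floyd, Vaughan Pratt, Ronald Rivest, and Robert Tarjan, \emph{Time bounds for selection}. J. Comput. System Sci. \textbf{7} (1973), 448--461.

\bibitem[DH]{DH} Adrien Douady and John Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes I, II}. Publications Math\'ematiques d'Orsay, 1984 and 1985.

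\bibitem[DL]{DL} L. M. Delves and J. N. Lyness, \emph{A numerical method for locating the zeros of an analytic function}. Math. Comp. \textbf{21} (1967), 543--560.

\bibitem[GSS]{GSS} Torben Grabbel, Nedim Srkalovic, and Dierk Schleicher, \emph{The Ehrlich--Aberth root finder is not generally convergent}. arXiv:2611.02143.

\bibitem[HSS]{HSS} John Hubbard, Dierk Schleicher, and Scott Sutherland, \emph{How to find all roots of complex polynomials by Newton's method}. Invent. Math. \textbf{146} (2001), 1--33.

\bibitem[IP]{IP} R\'emi Imbach and Victor Pan, \emph{Accelerated subdivision for clustering roots of polynomials given by evaluation oracles}. arXiv:2206.08622.

\bibitem[LV]{LV} Anand Louis and Santosh Vempala, \emph{Accelerated Newton iteration for roots of black box polynomials}. Proc. 57th IEEE Symposium on Foundations of Computer Science, 2016.

\bibitem[MV]{MV} Nicolae Mihalache and Fran\c{c}ois Vigneron, \emph{How to split a tera-polynomial}. arXiv:2402.06083.

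\bibitem[P1]{P1} Victor Pan, \emph{Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding}. J. Symbolic Comput. \textbf{33} (2002), 701--733.

\bibitem[P2]{P2} Victor Pan, \emph{Polynomial root-finding and algebraic eigenvalue problem}. arXiv:1805.12042.

\bibitem[P3]{P3} Victor Pan, \emph{Good news for polynomial root-finding}. arXiv:2301.11268.

\bibitem[RSS]{RSS} Marvin Randig, Dierk Schleicher, and Robin Stoll, \emph{Newton's method in practice II: The iterated refinement Newton method and near-optimal complexity for finding all roots of some polynomials of very large degrees}. arXiv:1703.05847.

\bibitem[ReSS]{ReSS} Bernhard Reinke, Dierk Schleicher, and Michael Stoll, \emph{The Weierstrass root finder is not generally convergent}. arXiv:2004.04777.

\bibitem[Sch]{Sch} Dierk Schleicher, \emph{On the efficient global dynamics of Newton's method for complex polynomials}. arXiv:1108.5773.

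\bibitem[Sch\"o]{Scho} Arnold Sch\"onhage, \emph{The fundamental theorem of algebra in terms of computational complexity}. Technical report, Universit\"at T\"ubingen, 1982.

\bibitem[SH]{SH} Michael Shamos and Dan Hoey, \emph{Closest-point problems}. Proc. 16th IEEE Symposium on Foundations of Computer Science (1975), 151--162.

\bibitem[W]{W} Hermann Weyl, \emph{Randbemerkungen zu Hauptproblemen der Mathematik}. Math. Z. \textbf{20} (1924), 131--150.

\end{thebibliography}
\end{document}
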